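\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ls}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Oc}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\trdeg}{tr.deg}

\title[Finiteness of the blowup set]{Finiteness of the blowup set for all solutions of a generic semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
$$\partial_tu=\Delta u+V(x)u^p$$
in any dimension, with a Sobolev subcritical exponent. For constant $V$, some solutions blow up on a sphere. We prove that for $V$ in a residual set of smooth positive functions, \emph{every} nonnegative solution has only isolated blowup points, whatever its initial and boundary data. Their number in a ball is bounded independently of the solution, once the size of the domain and the lifespan are bounded from below. The proof shows that the blowup points close to a given one almost solve a system of $N$ polynomial equations, attached to the unstable modes in similarity variables. When $V$ contains a small oscillating term, the coefficients of high order of this system do not depend on the solution, up to a small error. Ax's transcendence theorem then bounds the multiplicity of its zeros.
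\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the nonnegative classical solutions of
\begin{equation}\label{eq}
\partial_tu=\Delta u+V(x)u^p,\qquad (x,t)\in\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^N$ is open, $N\ge1$, and
$$p>1,\qquad (N-2)p<N+2,\qquad V\in\mathcal U=\{V\in C_b^\infty(\R^N):\ \inf V>0\}.$$
Here $C_b^\infty$ is the Fr\'echet space of smooth functions whose derivatives of all orders are bounded. No boundary condition is imposed. A point $a\in\Omega$ is a \emph{blowup point} if $u$ is unbounded in every neighborhood of $(a,T)$.

We first recall what is known about the set of these points when $V\equiv1$. In one dimension, the blowup points of a solution which is not constant in space are isolated. This is due to Chen and Matano \cite{CM} on bounded intervals, and to Herrero and Vel\'azquez \cite{HVa} on the line. Merle \cite{Mer} constructed solutions with any given finite set of blowup points. The Chen--Matano theorem is false for $N\ge2$, since Giga and Kohn \cite{GK} found solutions blowing up on a sphere. For the Cauchy problem, Vel\'azquez \cite{Velb} proved that the blowup set of a nonconstant solution has locally finite $(N-1)$-dimensional measure. He also showed that points with a nondegenerate profile are isolated \cite{Vela}.

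Non-isolated blowup points are much less understood. Under a nondegeneracy condition, and assuming that the blowup set contains a continuum of the expected dimension, Zaag \cite{Za,Zb} and Ghoul, Nguyen and Zaag \cite{GNZ} proved that this set is locally a manifold. In the plane, Merle and Zaag \cite{MZa} found constraints on the way blowup points may accumulate at a degenerate one. In \cite{MZb} they constructed a degenerate point which is isolated. For nonconstant $V$, the rate and the location of blowup are studied in \cite{CER,CZ}.

As pointed out in \cite{MZa,MZb}, the known examples of non-isolated blowup points all come from a symmetry of the equation. This raises the following question: \emph{do such points still occur, for suitably chosen data, when the equation is slightly perturbed, or does the Chen--Matano theorem then hold in every dimension?} The data form an infinite dimensional parameter, so a transversality argument does not give the answer. We prove that the second alternative holds for a generic coefficient.

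\begin{theorem}[\textbf{Finiteness of the blowup set for a generic coefficient}]\label{th1}
For every $R>0$ there is an open dense set $\mathcal G_R\subset\mathcal U$ such that each $V\in\mathcal G_R$ has the following property for some integer $n_*$:
\begin{equation}\label{prop}
\begin{array}{l}
\text{for all $x_*$ and $T$, every nonnegative solution in $B(x_*,3R)\times(T-9R^2,T)$}\\
\text{has at most $n_*$ blowup points in $B(x_*,R)$.}
\end{array}
\end{equation}
In particular, let $V$ belong to the residual set $\bigcap_{j\ge1}\mathcal G_{1/j}$. Then:
\begin{itemize}
\item[(i)] All the blowup points of every nonnegative solution of \eqref{eq} are isolated. Their number in a compact set $\Sigma\subset\Omega$ is bounded in terms of $V$, $\Sigma$, $\Omega$ and a positive lower bound for $T$.
\item[(ii)] Every nonnegative solution of the Cauchy problem with initial datum in $C_0(\R^N)$ has a finite blowup set.
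\end{itemize}
\end{theorem}

The perturbation which we use is explicit. Let $J=5N$, and fix $\lambda_1,\dots,\lambda_J\in\R^N$ whose $JN$ coordinates are algebraically independent over $\Q$. Set
\begin{equation}\label{HG}
H(z)=\sum_{j=1}^J\cos(\lambda_j\cdot z),\qquad G=-\Delta H.
\end{equation}

\begin{theorem}[\textbf{Effect of a small oscillation}]\label{th2}
For each integer $m\ge2$ there is an integer $K=K(m,N)$ such that the following holds. Given $\Lambda\ge1$ and $R>0$, there is $r_0>0$ such that, for each $r\in(0,r_0]$, property \eqref{prop} holds with a single $n_*$ for all the coefficients
\begin{equation}\label{V}
V(x)=V_0(x)+r^mG(x/r),\qquad V_0\in\mathcal U,\quad V_0\ge\Lambda^{-1},\quad \|V_0\|_{C^{K+1}}\le\Lambda .
\end{equation}
\end{theorem}

\begin{remark}
One may take $V_0\equiv1$. Thus, for $r$ small, no nonnegative solution of $\partial_tu=\Delta u+(1+r^mG(x/r))u^p$ in $\R^N\times(0,T)$ with $T\ge1$ blows up on a curve.
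\end{remark}

\begin{remark}
Theorem \ref{th1} is not a statement about generic data, such as the theorem of Herrero and Vel\'azquez \cite{HVb} in one dimension, or the result of \cite{DHS} for mean curvature flow. The exceptional set of coefficients is the same for all solutions, and no solution is discarded. Degenerate profiles and multiple blowup points are allowed.
\end{remark}

\begin{remark}
The uniform bound in \eqref{prop} is new even for $N=1$. It fails there for $V\equiv1$, because of periodic solutions with small period. Our bound $n_*$ is not effective. Our results also do not decide whether the particular equation with $V\equiv1$ has a solution in $\R^2$ blowing up on an ellipse.
\end{remark}

The proof has three ingredients.
\begin{itemize}
\item[-] \emph{Reduction to finitely many equations.} In similarity variables centered at a blowup point, the linearized operator has $N+1$ unstable modes. The constructions of Bricmont and Kupiainen \cite{BK} and of Merle and Zaag \cite{MZ97} adjust the data to control these modes. We keep the solution fixed and move the center by a vector $b$; recentering is also used to locate neighboring blowup points in \cite{MZa}. The Lyapunov--Perron method then gives a polynomial system in $b$, which every neighboring blowup point solves up to an error $O(|b|^{K+1})$. No assumption on the blowup profile is needed.
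\item[-] \emph{Identification of the top coefficients.} At the scale $r$, the coefficients of order at least $m+2$ of this system are close to those of $\nabla H$. The solution may affect the remaining coefficients in an arbitrary way.
\item[-] \emph{A multiplicity bound.} That zeros of infinite multiplicity have infinite codimension is a classical principle, due to Tougeron \cite{Tou}. We need a version which is uniform with respect to the uncontrolled coefficients, and we deduce it from Ax's theorem \cite{Ax}.
\end{itemize}

The paper is organized as follows. Section \ref{s2} contains a formal computation and the setting of the problem. In Section \ref{s3} we prove the two theorems, assuming three technical statements. The main one, the reduction to a polynomial system, is proved in Section \ref{s4}. Appendix \ref{sA} gives uniform blowup estimates, and Appendix \ref{sB} contains the algebraic arguments.

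\section{Setting of the problem.}\label{s2}

Throughout the paper,
$$\beta=\frac1{p-1},\qquad \kappa(a)=\Big(\frac{\beta}{V(a)}\Big)^\beta .$$
We shift time so that $T=0$.

\subsection{A formal computation.}
This subsection is heuristic and is not used in the proofs. The function $v=\beta u^{1-p}$ satisfies
$$\partial_tv=\Delta v-p\beta\frac{|\nabla v|^2}{v}-V,$$
and the blowup points are the zeros of the nonnegative function $v(\cdot,0)$. Let us drop the gradient term. For $V$ as in \eqref{V}, we get $v=\bar v-r^{m+2}H(x/r)$, where $\partial_t\bar v=\Delta\bar v-V_0$. The function $\bar v$ depends on the data, but it is smooth at scale one. Near a point $a$ and at scale $r$, it is therefore a polynomial of degree $m+2$, up to $o(r^{m+2})$. Since blowup points are critical points of $v(\cdot,0)$, those of the form $a+rz$ should satisfy
$$\nabla H(a/r+z)+(\text{a polynomial map of degree}\le m+1)+o(1)=0 .$$
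Such a system should have few solutions, because $\nabla H$ is far from algebraic along every curve. The difficulty is that the gradient term cannot be dropped, and that $v(\cdot,0)$ is not smooth at blowup points. For this reason we work with the unstable modes in place of $v(\cdot,0)$.

\subsection{Similarity variables with a moving center.}
Fix $m\ge2$, $K\ge m+2$, $\Lambda\ge1$ and $R>0$, and write $B_\ell=B(x_*,\ell)$. Let $u\ge0$ be a solution in $B_{3R}\times(-9R^2,0)$, and let $\Sc$ be the set of its blowup points in $B_R$. The following estimates are proved in Appendix \ref{sA}.

\begin{proposition}[\textbf{Uniform behavior near blowup points}]\label{unif}
Assume that $V\ge(2\Lambda)^{-1}$ and $\|V\|_{C^1}\le2\Lambda$. There are $C>0$, $d_0\in(0,R/4)$ and a function $\omega(t)\to0$ as $t\to0$, depending only on $N,p,\Lambda,R$, such that for $-R^2\le t<0$:
\begin{itemize}
\item[(i)] $|D^j u(x,t)|\le C|t|^{-\beta-j/2}$ for $x\in B_{2R}$ and $j=0,1,2$;
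\item[(ii)] $\big||t|^\beta u(a+x,t)-\kappa(a)\big|\le\omega(t)\big(1+|x|/\sqrt{|t|}\big)$ for $a\in\Sc$ and $|x|\le R/2$;
\item[(iii)] $u(a+x,t)\ge C^{-1}(|x|^2+|t|)^{-\beta}$ for $a\in\Sc$, $|x|\le d_0$ and $|t|\le d_0^2$.
\end{itemize}
\end{proposition}

From now on $V$ is given by \eqref{V} and $r$ is small. Proposition \ref{unif} applies, and
\begin{equation}\label{Ak}
\|V\|_{C^k}\le CA_k\quad(0\le k\le K+1),\qquad\text{where } A_k=\max(1,r^{m-k}).
\end{equation}
We use the times
$$s_0=2\log|\log r|,\qquad s_r=2|\log r|,\qquad\text{and set}\quad\sigma=s-s_r .$$
Take $\chi\in C_c^\infty(B(0,d_0/4))$ equal to $1$ on $B(0,d_0/8)$, and $\chi_1\in C_c^\infty(B(0,d_0/8))$ equal to $1$ on $B(0,d_0/16)$, both with values in $[0,1]$. Fix $a\in\Sc$. For $|b|\le r$, $y\in\R^N$ and $s\ge s_0$, put
$$x=e^{-s/2}y,\qquad u_b=u(a+b+x,-e^{-s}),\qquad w^b(y,s)=e^{-\beta s}\chi(x)u_b .$$
The cutoffs are always evaluated at $x=e^{-s/2}y$. Then
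\begin{equation}\label{eqw}
\partial_sw^b=(\Ls-p\beta)w^b+g^b(w^b)^p+f^b,\qquad \Ls=\Delta-\tfrac12y\cdot\nabla+1,
\end{equation}
where
\begin{align*}
g^b&=\chi_1V(a+b+x),\\
f^b&=e^{-p\beta s}\big[(\chi-\chi_1)V(a+b+x)u_b^p-2\nabla_x\chi\cdot\nabla_x u_b-u_b\Delta_x\chi\big].
\end{align*}
We write $w=w^0$. If $a+b\in\Sc$, Proposition \ref{unif} gives
\begin{equation}\label{wb}
|w^b|+|\nabla w^b|+|D^2w^b|\le C,\qquad w^b\ge C^{-1}(1+|y|^2)^{-\beta}\ \text{ on the support of }\chi_1 .
\end{equation}
It also gives $w^b-\kappa(a)\to0$ as $r\to0$, uniformly for $s\ge s_0$ and $y$ in compact sets.

Let $\rho=(4\pi)^{-N/2}e^{-|y|^2/4}$. We denote by $\|\cdot\|_q$ the norm of $L^q_\rho$, by $\langle\cdot,\cdot\rangle$ the product of $L^2_\rho$, by $H^j_\rho$ the corresponding Sobolev spaces, and by $H^{-1}_\rho$ the dual of $H^1_\rho$. The operator $\Ls$ is self-adjoint in $L^2_\rho$. Its eigenvalues are $1-n/2$, $n\ge0$, and the eigenfunctions are the Hermite polynomials of degree $n$. The unstable space is
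$$E=\operatorname{span}(1,y_1,\dots,y_N).$$
We shall use the standard inequalities
\begin{equation}\label{gauss}
\||y|v\|_2\le C\|v\|_{H^1_\rho},\qquad \|v\|_{H^2_\rho}\le C\|(2-\Ls)v\|_2 .
\end{equation}

\section{Proof of the theorems, assuming the technical results.}\label{s3}

The first statement is the analytic part of the proof. It is established in Section \ref{s4}.

\begin{proposition}[\textbf{Reduction to a polynomial system}]\label{red}
For every $\varepsilon>0$ there is $r_0>0$ such that, for each $r\le r_0$, there is a constant $C_r$ with the following property. For all $V$ as in \eqref{V}, all solutions $u$ and all $a\in\Sc$, there is a polynomial map $P:\R^N\to\R^N$ of degree at most $K$, with $P(0)=0$ and coefficients bounded by $C_r$, such that:
\begin{itemize}
\item[(i)] $|\partial^\alpha P(0)-\partial^\alpha\nabla H(a/r)|\le\varepsilon$ for $m+2\le|\alpha|\le K$;
\item[(ii)] $|P(z)|\le C_r|z|^{K+1}$ whenever $|z|\le1$ and $a+rz\in\Sc$.
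\end{itemize}
\end{proposition}

The other two statements are proved in Appendix \ref{sB}. Let $\mathcal R=\C[[z_1,\dots,z_N]]$, with maximal ideal $\mm$, and let $(P)$ be the ideal generated by the components of $P\in\mathcal R^N$. For $\varphi\in(\R/2\pi\mathbb Z)^J$, set
$$H_\varphi(z)=\sum_{j=1}^J\cos(\lambda_j\cdot z+\varphi_j).$$
Every translate of $H$ is of this form.

\begin{proposition}[\textbf{Bounded multiplicity}]\label{mult}
For every $d\ge1$ there are an integer $n>d$ and $\varepsilon>0$ with the following property. If $P\in\mathcal R^N$ satisfies, for some $\varphi$,
\begin{equation}\label{close}
|\partial^\alpha P(0)-\partial^\alpha\nabla H_\varphi(0)|\le\varepsilon\qquad\text{for } d<|\alpha|\le n,
\end{equation}
then $\mm^n\subset(P)$. In particular, $\dim\mathcal R/(P)\le n^N$.
\end{proposition}

\begin{lemma}[\textbf{Counting approximate zeros}]\label{count}
Let $\mathcal P$ be a compact set of polynomial maps $\C^N\to\C^N$ of degree at most $K$, each satisfying $P(0)=0$ and $\dim\mathcal R/(P)\le K$. For every $A>0$ there is $\delta\in(0,1)$ such that no $P\in\mathcal P$ admits points $z^0,\dots,z^K$ with
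$$0<|z^j|\le\delta,\qquad |z^{j+1}|\le\tfrac14|z^j|,\qquad |P(z^j)|\le A|z^j|^{K+1}.$$
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
Let $n$ and $\varepsilon$ be given by Proposition \ref{mult} with $d=m+1$, and set $K=n^N$. Take $r_0$ from Proposition \ref{red}, and fix $r\le r_0$. Let $\mathcal P$ be the set of polynomial maps of degree at most $K$ which vanish at $0$, have coefficients bounded by $C_r$, and satisfy \eqref{close} for some $\varphi$. This set is compact. By Proposition \ref{mult}, Lemma \ref{count} applies to it with $A=C_r$ and gives a number $\delta$.

Choose $n_0$ such that $B_R$ is covered by $n_0$ sets of diameter at most $\delta r$. Choose $n_1$ such that every bounded set in $\R^N$ of diameter $D$ is covered by $n_1$ sets of diameter at most $D/8$. We claim that $\#\Sc\le n_0n_1^K$.

If not, the pigeonhole principle gives finite sets $\Sc\supset S_0\supset\dots\supset S_K$ such that $\#S_K\ge2$ and their diameters satisfy $D_0\le\delta r$ and $D_{j+1}\le D_j/8$. Pick $a\in S_K$, and $a_j\in S_j$ with $|a_j-a|\ge D_j/2$. The points $z^j=(a_j-a)/r$ satisfy
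$$0<|z^j|\le\delta,\qquad |z^{j+1}|\le\tfrac14|z^j| .$$
The map $P$ associated with $a$ by Proposition \ref{red} belongs to $\mathcal P$, and $|P(z^j)|\le C_r|z^j|^{K+1}$. This contradicts Lemma \ref{count}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
Let $\mathcal G_R$ be the interior of the set of $V\in\mathcal U$ for which \eqref{prop} holds with some $n_*$. Given $V_*\in\mathcal U$ and $j\ge0$, take $m=j+2$ and $K=K(m,N)$. Choose $\Lambda$ so that the conditions on $V_0$ in \eqref{V} hold in a $C^{K+1}$-neighborhood of $V_*$. By Theorem \ref{th2}, the function $V_*+r^mG(\cdot/r)$ belongs to $\mathcal G_R$ for small $r$. It tends to $V_*$ in $C^j$ as $r\to0$. Hence $\mathcal G_R$ is dense.

Item (i) follows by covering $\Sigma$ with finitely many balls of radius $R=1/j$, where $j$ is large. In the setting of (ii), Proposition \ref{unif}(ii) gives a time $t_1$ before blowup and $c>0$ such that $u(a,t_1)\ge c$ at every blowup point $a$. Since $u(t_1)\in C_0(\R^N)$, the blowup set is bounded, and (i) applies.
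\end{proof}

\section{Reduction to a polynomial system.}\label{s4}

In this section we prove Proposition \ref{red}. Constants, smallness conditions on $r$ and terms $o(1)$ as $r\to0$ may depend on $N,p,m,K,\Lambda,R$. They never depend on $V_0$, $u$, $a$ or $b$.

Let $A>0$ be a quantity which may depend on $r$ and $b$. We write $v=\Oc(A)$ if, for every $\gamma>0$ and every $q\in[2,\infty)$,
$$\|v(s)\|_q\le C_{\gamma,q}\,r^{-\gamma}e^{\gamma s}A\qquad\text{for all }s\ge s_0,$$
provided that $r$ is small enough in terms of $\gamma$ and $q$. For a function of $y$ alone, this is required at $s=s_0$. By H\"older's inequality, $\Oc(A)\Oc(A')=\Oc(AA')$. Polynomials in $y$ are $\Oc(1)$, and so are the powers of $e^{s_0}=|\log r|^2$. By \eqref{wb}, every real power of $w$, restricted to the support of $\chi_1$, is $\Oc(1)$. Only finitely many pairs $(\gamma,q)$ are used in the end.

\subsection{A linear estimate.}
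We call $c(y,s)$ a \emph{small potential} if $|c|\le C$ everywhere and $|c|\le\theta$ for $|y|\le1/\theta$ and $s\ge s_0$, where $\theta=\theta(r)\to0$ as $r\to0$. In that case \eqref{gauss} gives
\begin{equation}\label{small}
\|c(s)v\|_2\le C\theta\|v\|_{H^1_\rho}.
\end{equation}
For $0<\mu\le1/4$, define the spaces $X_\mu$ and $Y_\mu$ by
$$\|v\|_{X_\mu}^2=\sup_{s\ge s_0}e^{-2\mu s}\|v\|_2^2+\int_{s_0}^\infty e^{-2\mu s}\|v\|_{H^1_\rho}^2ds,\qquad
\|F\|_{Y_\mu}^2=\int_{s_0}^\infty e^{-2\mu s}\|F\|_{H^{-1}_\rho}^2ds .$$

\begin{lemma}[\textbf{Solutions with slow growth}]\label{lin}
Let $c$ be a small potential, and let $r$ be small in terms of $\mu$. For $\phi\in L^2_\rho$ and $F\in Y_\mu$, the problem
\begin{equation}\label{linpb}
\partial_sv=(\Ls+c)v+F,\qquad v(s_0)-\phi\in E,
\end{equation}
has a unique solution in $X_\mu$, and $\|v\|_{X_\mu}\le C_\mu(\|\phi\|_2+\|F\|_{Y_\mu})$. If $\phi$ and $F$ are $\Oc(A)$, then the solution in $X_{1/4}$ satisfies
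$$v=\Oc(A),\qquad \|v\|_{X_\mu}\le C_\mu r^{-\mu}A .$$
\end{lemma}

\begin{proof}
Suppose first that $c=0$, and expand in Hermite polynomials. Integrate the components in $E$ from $+\infty$ and the other components from $s_0$. Since $|1-n/2-\mu|\ge(1+n)/C_\mu$ for all $n\ge0$, Young's inequality in the variable $s$ gives the estimate. Uniqueness holds because $e^s$ and $e^{s/2}y_i$ are not in $X_\mu$. The general case follows from \eqref{small} by a Neumann series. As $X_\mu\subset X_{1/4}$, the solution does not depend on $\mu$.

If $\phi$ and $F$ are $\Oc(A)$, then $\|\phi\|_2+\|F\|_{Y_\mu}\le C_\mu r^{-\mu}A$ for each $\mu$. This gives the bound in $X_\mu$, hence the $L^2_\rho$ part of $v=\Oc(A)$. It also gives the $L^q_\rho$ bounds at $s=s_0$, because $E$ has finite dimension. Since $c$ is bounded, we have for $s\ge s'\ge s_0$
$$|v(s)|\le e^{C(s-s')}\Big(e^{(s-s')\Ls}|v(s')|+\int_{s'}^se^{(s-\tau)\Ls}|F(\tau)|\,d\tau\Big).$$
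The operator $e^{t(\Ls-1)}$ is a contraction on $L^q_\rho$. By Nelson's theorem \cite{Nel}, it is also a contraction from $L^2_\rho$ to $L^q_\rho$ when $e^t\ge q-1$. Taking $s'=\max(s_0,s-\log q)$, we obtain the $L^q_\rho$ bound.
\end{proof}

\subsection{Expansion with respect to the center.}
We first estimate the terms of \eqref{eqw} which will be treated as given.

\begin{lemma}\label{data}
For $|b|\le r$ and $1\le k=|\alpha|\le K+1$,
$$|\partial_b^\alpha g^b|\le CA_k,\qquad \partial_b^\alpha f^b=\Oc(1),\qquad \partial^\alpha_bw^b(s_0)=\Oc(A_{k-1}).$$
If $k\ge m+2$, then $\partial^\alpha_bw^b(s_0)=\Oc(r^{m-k+3/2})$.
\end{lemma}

\begin{proof}
The first bound is \eqref{Ak}. We claim that, for $|t|\le d_0^2/2$,
\begin{equation}\label{tame}
\|u(t)\|_{C^{j+1,1/2}(B(a,d_0/2))}\le C|t|^{-C}A_j,\qquad 0\le j\le K+1 .
\end{equation}
On $B(a,d_0)\times[2t,t]$ we have $C^{-1}\le u\le C|t|^{-\beta}$. We argue by induction on $j$, on a decreasing sequence of subcylinders. The previous steps bound the derivatives of $u$ of order $i\le j$ by $C|t|^{-C}A_i$. Since $A_iA_l\le A_{i+l}$, the derivatives of order $j$ of $Vu^p$ are bounded by $C|t|^{-C}A_j$. The interior $C^{1,1/2}$ estimate for the heat equation with bounded source, applied to the derivatives of order $j$ of $u$, gives \eqref{tame}.

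At $t=-e^{-s_0}$, estimate \eqref{tame} gives $\partial^\alpha_bw^b(s_0)=\Oc(A_{k-1})$. For $k\ge m+2$, interpolating $C^k$ between $C^{k-1,1/2}$ and $C^{k,1/2}$ replaces $A_{k-1}$ by $(A_{k-2}A_{k-1})^{1/2}=r^{m-k+3/2}$.

Finally, $\partial_b^\alpha f^b$ is bounded by $Cr^{-C}e^{Cs}$ and is supported in $|y|\ge d_0e^{s/2}/16$. Its $L^q_\rho$ norm is thus at most $Cr^{-C}e^{Cs}\exp(-e^s/C_q)$. This is bounded, because $e^s\ge|\log r|^2$.
\end{proof}

Let $g_\alpha$, $f_\alpha$ and $\phi_\alpha$ be the Taylor coefficients at $b=0$ of $g^b$, $f^b$ and $w^b(s_0)$. Set
$$c=pg_0w^{p-1}-p\beta .$$
Since $V(a)\kappa(a)^{p-1}=\beta$, this is a small potential.

We now construct a formal solution $w+\sum_{|\alpha|\ge1}b^\alpha v_\alpha$ of \eqref{eqw} whose coefficients grow slowly. For $1\le k=|\alpha|\le K$, and by induction on $k$, let $v_\alpha\in X_{1/4}$ be the solution of
\begin{equation}\label{va}
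\partial_sv_\alpha=(\Ls+c)v_\alpha+F_\alpha,\qquad \Phi_\alpha:=v_\alpha(s_0)-\phi_\alpha\in E,
\end{equation}
where
\begin{equation}\label{Fa}
F_\alpha=f_\alpha+g_\alpha w^p+\sum\binom pj\,g_{\alpha_0}w^{p-j}v_{\alpha_1}\cdots v_{\alpha_j}.
\end{equation}
The sum runs over $j\ge1$ and $\alpha_0+\dots+\alpha_j=\alpha$, with $\alpha_1,\dots,\alpha_j\ne0$ and $|\alpha_i|\le k-1$ for all $i\ge0$. Since $x/r=e^{-\sigma/2}y$, we have
\begin{equation}\label{ga}
g_\alpha=\frac{\chi_1}{\alpha!}\partial^\alpha V_0(a+x)+r^{m-k}\chi_1\Gamma_\alpha,\qquad
\Gamma_\alpha=\frac1{\alpha!}(\partial^\alpha G)\big(a/r+e^{-\sigma/2}y\big).
\end{equation}
We isolate the most oscillating term by writing
$$F_\alpha=r^{m-k}\chi_1w^p\Gamma_\alpha+\tilde F_\alpha .$$

Let $k_0,\dots,k_j$ be nonnegative integers with sum $k$. If at most one of them exceeds $m$, then $\prod A_{k_i}=A_{\max k_i}$. Otherwise $\prod A_{k_i}\le r^{2m-k}\le A_{k-2}$, because $m\ge2$. In both cases,
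\begin{equation}\label{prod}
\prod_i A_{k_i}\le\max\big(A_{\max k_i},A_{k-2}\big).
\end{equation}
By \eqref{prod}, Lemmas \ref{lin} and \ref{data} and induction, the functions $v_\alpha$ are well defined, and
\begin{equation}\label{crude}
\tilde F_\alpha=\Oc(A_{k-1}),\qquad v_\alpha=\Oc(A_k).
\end{equation}

\begin{lemma}[\textbf{The equation satisfied by neighboring blowup points}]\label{rem}
If $|b|\le r$ and $a+b\in\Sc$, then
$$\sum_{1\le|\alpha|\le K}b^\alpha\Phi_\alpha=\Oc\big((|b|/r)^{K+1}\big).$$
\end{lemma}

\begin{proof}
Let $h=|b|/r\le1$. Since $A_k\le r^{-k}$, the quantities $b^\alpha g_\alpha$, $b^\alpha f_\alpha$, $b^\alpha\phi_\alpha$ and $b^\alpha v_\alpha$ are $\Oc(h^{|\alpha|})$. The Taylor remainders of order $k+1$ of $g^b$, $f^b$ and $w^b(s_0)$ are $\Oc(h^{k+1})$. Set
$$e_k=w^b-w-\sum_{1\le|\alpha|<k}b^\alpha v_\alpha .$$
By \eqref{wb}, $e_k\in X_{1/4}$. We prove that $e_k=\Oc(h^k)$ for $1\le k\le K+1$.

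For $k=1$, we have
$$\partial_se_1=(\Ls+\bar c)e_1+(g^b-g^0)(w^b)^p+f^b-f^0,\qquad \bar c=pg_0\int_0^1(w+\tau e_1)^{p-1}d\tau-p\beta .$$
Because $a$ and $a+b$ are both blowup points, $\bar c$ is a small potential. The source and $e_1(s_0)$ are $\Oc(h)$, so Lemma \ref{lin} gives $e_1=\Oc(h)$.

Assume that $e_k=\Oc(h^k)$ for some $k\le K$. The lower bound in \eqref{wb} holds for both $w$ and $w^b$, so Taylor's formula gives
$$g^b(w^b)^p=\Big(\sum_{|\alpha|\le k}b^\alpha g_\alpha\Big)\Big(\sum_{j=0}^k\binom pjw^{p-j}e_1^j\Big)+\Oc(h^{k+1}).$$
Keep the term $pg_0w^{p-1}e_1$ unchanged. In every other term, a factor $e_1$ is multiplied by a quantity which is $\Oc(h)$. There we may replace $e_1$ by $\sum_{1\le|\alpha|<k}b^\alpha v_\alpha$, with an error $\Oc(h^{k+1})$. The monomials in $b$ of degree larger than $k$ are also $\Oc(h^{k+1})$, and those of degree $1,\dots,k$ are the ones in \eqref{Fa}. Subtracting \eqref{va}, we get
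$$\partial_se_{k+1}=(\Ls+c)e_{k+1}+\Oc(h^{k+1}),\qquad
e_{k+1}(s_0)=-\sum_{1\le|\alpha|\le k}b^\alpha\Phi_\alpha+\Oc(h^{k+1}).$$
The last sum belongs to $E$, so Lemma \ref{lin} gives $e_{k+1}=\Oc(h^{k+1})$. The lemma follows from the formula for $e_{K+1}(s_0)$.
\end{proof}

\subsection{The coefficients of high order.}
The bound \eqref{crude} on $\tilde F_\alpha$ is just too weak for our purpose, and we improve it by using the oscillation of $G$. The function $\Gamma_\alpha$ is a combination, with bounded coefficients, of the exponentials $\exp(\pm ie^{-\sigma/2}\lambda_j\cdot y)$. One integration by parts and \eqref{gauss} give
\begin{equation}\label{osc1}
\|\eta\Gamma_\alpha\|_{H^{-1}_\rho}\le C\min(1,e^{\sigma/2})\|\eta\|_{H^1_\rho}\le Cr^{1/4}e^{s/8}\|\eta\|_{H^1_\rho}.
\end{equation}
By \eqref{wb}, the derivatives of order at most two of $\chi_1w^p$ and $\chi_1w^{p-1}$ are bounded by a fixed polynomial in $|y|$. Two integrations by parts therefore give
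\begin{equation}\label{osc2}
|\langle\xi,\chi_1w^p\Gamma_\alpha\rangle|\le C\min(1,e^{\sigma})\|\xi\|_{H^2_\rho}.
\end{equation}

\begin{lemma}\label{fine}
If $m+2\le k=|\alpha|\le K$, then $\|\tilde F_\alpha\|_{Y_{1/4}}\le Cr^{m-k+11/10}$.
\end{lemma}

\begin{proof}
By \eqref{prod}, all the terms of $\tilde F_\alpha$ are $\Oc(A_{k-2})=\Oc(r^{m-k+2})$, except for the products in \eqref{Fa} which contain an index $\alpha'$ of length $k-1$. The only other nonzero index $\alpha''$ in such a product has length $1$. There are two cases.

\emph{Case 1: the product is a multiple of $g_{\alpha'}w^{p-1}v_{\alpha''}$.} The contribution of $V_0$ in \eqref{ga} is $\Oc(1)$. For the other contribution, we apply \eqref{osc1} with $\eta=\chi_1w^{p-1}v_{\alpha''}$. Note that
$$\|\eta\|_{H^1_\rho}\le C\big(\|v_{\alpha''}\|_{H^1_\rho}+\|v_{\alpha''}\|_4\big).$$
Lemma \ref{lin} gives $v_{\alpha''}=\Oc(1)$ and $\|v_{\alpha''}\|_{X_{1/8}}\le Cr^{-1/8}$. The $Y_{1/4}$ norm of this contribution is thus at most
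$$Cr^{m-k+1}r^{1/4}\Big(\int_{s_0}^\infty e^{-s/4}\|\eta\|^2_{H^1_\rho}ds\Big)^{1/2}\le Cr^{m-k+9/8}.$$

\emph{Case 2: the product is $v_{\alpha'}$ times a factor $\Oc(1)$.} Both $\phi_{\alpha'}$ and $\tilde F_{\alpha'}$ are $\Oc(r^{m-k+2})$. Applying \eqref{osc1} with $\eta=\chi_1w^p$, we get $\|F_{\alpha'}\|_{Y_{1/4}}\le Cr^{m-k+5/4}$. Lemma \ref{lin} yields
$$\|v_{\alpha'}(s)\|_2\le Cr^{m-k+5/4}e^{s/4}.$$
We interpolate with the $L^6_\rho$ bound contained in \eqref{crude}. For every $\gamma>0$,
$$\|v_{\alpha'}(s)\|_3\le\|v_{\alpha'}\|_2^{1/2}\|v_{\alpha'}\|_6^{1/2}\le C_\gamma r^{m-k+9/8-\gamma}e^{(1/8+\gamma)s}.$$
Estimating the other factor in $L^6_\rho$ and taking $\gamma$ small, we obtain the result.
\end{proof}

We next construct the solutions of the adjoint equation which correspond to the modes $y_i$. We normalize them at the time $s_r$, when the parabolic length equals $r$. Let $\nu=1/50$, and for functions on $\R^N\times\R$ set
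$$\|\zeta\|_Z^2=\sup_{\sigma\in\R}e^{-2\nu|\sigma|}\|\zeta\|_2^2+\int_\R e^{-2\nu|\sigma|}\|\zeta\|_{H^2_\rho}^2\,d\sigma .$$

\begin{lemma}[\textbf{Adjoint modes}]\label{adj}
For $1\le i\le N$, the equation $-\partial_s\psi=(\Ls+c)\psi$, $s\ge s_0$, has a solution
$$\psi_i=e^{-\sigma/2}(y_i+\zeta_i),\qquad \|\zeta_i\|_Z=o(1).$$
It satisfies
\begin{equation}\label{psib}
\|\psi_i(s)\|_2\le Cr^{-1-2\nu}e^{-(1/2-\nu)s},\qquad
\int_{s_0}^\infty|\langle\psi_i,F\rangle|\,ds\le Cr^{-1-2\nu}\|F\|_{Y_{1/4}} .
\end{equation}
\end{lemma}

\begin{proof}
Extend $c$ by zero for $s<s_0$. We have to solve
$$-\partial_\sigma\zeta=(\Ls-\tfrac12)\zeta+F,\qquad F=c\,(y_i+\zeta).$$
For a given $F$, the component of degree $n$ satisfies $\zeta_n'=\frac{n-1}2\zeta_n-F_n$. We integrate it from $-\infty$ if $n=0$, from $0$ if $n=1$, and from $+\infty$ if $n\ge2$. Young's inequality and \eqref{gauss} give
$$\|\zeta\|_Z^2\le C\int_\R e^{-2\nu|\sigma|}\|F\|_2^2\,d\sigma .$$
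By \eqref{small}, the problem is a contraction in $Z$, and its solution satisfies $\|\zeta_i\|_Z\le C\theta$. Finally, $e^{-\sigma/2}=r^{-1}e^{-s/2}$ and $e^{\nu|\sigma|}\le r^{-2\nu}e^{\nu s}$ for $s\ge s_0$. This gives \eqref{psib}, with the Cauchy--Schwarz inequality for the second bound.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{red}}]
Define
$$P_i(z)=-\frac1{2\kappa(a)^pr^m}\sum_{1\le|\alpha|\le K}\langle\psi_i(s_0),\Phi_\alpha\rangle\,(rz)^\alpha,\qquad 1\le i\le N .$$
The bound on the coefficients follows from \eqref{crude}, Lemma \ref{data} and \eqref{psib}. Item (ii) follows from Lemma \ref{rem} with $b=rz$.

To prove (i), let $m+2\le k=|\alpha|\le K$. We have $\frac d{ds}\langle\psi_i,v_\alpha\rangle=\langle\psi_i,F_\alpha\rangle$. Moreover $\langle\psi_i,v_\alpha\rangle\to0$ as $s\to\infty$, by \eqref{psib} and the fact that $v_\alpha\in X_{1/4}$. Hence
\begin{equation}\label{pair}
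-\langle\psi_i(s_0),\Phi_\alpha\rangle=\langle\psi_i(s_0),\phi_\alpha\rangle+\int_{s_0}^\infty\langle\psi_i,\tilde F_\alpha\rangle\,ds+r^{m-k}I,
\end{equation}
where
$$I=\int_{s_0-s_r}^\infty e^{-\sigma/2}\langle y_i+\zeta_i,\chi_1w^p\Gamma_\alpha\rangle\,d\sigma .$$
By \eqref{psib} and Lemmas \ref{data} and \ref{fine}, the first two terms on the right of \eqref{pair} are bounded by $Cr^{m-k+1/10-2\nu}=o(r^{m-k})$.

By \eqref{osc2}, the contribution of $\zeta_i$ to $I$ is at most
$$C\int_\R e^{-|\sigma|/2}\|\zeta_i\|_{H^2_\rho}\,d\sigma=o(1).$$
In the contribution of $y_i$, the integrand is bounded by $Ce^{-|\sigma|/2}$. As $r\to0$, we have $s_0-s_r\to-\infty$, and $\|\chi_1w^p-\kappa(a)^p\|_2\to0$ uniformly for $s\ge s_0$. Therefore
$$I=\kappa(a)^p\int_\R e^{-\sigma/2}\langle y_i,\Gamma_\alpha\rangle\,d\sigma+o(1).$$
For $\lambda\ne0$, the identity $\int y\,e^{i\xi\cdot y}\rho\,dy=2i\xi e^{-|\xi|^2}$ gives
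$$\int_\R e^{-\sigma/2}\int_{\R^N}y\,\exp(ie^{-\sigma/2}\lambda\cdot y)\,\rho\,dy\,d\sigma
=2i\lambda\int_\R e^{-\sigma}\exp(-e^{-\sigma}|\lambda|^2)\,d\sigma=\frac{2i\lambda}{|\lambda|^2}.$$
The right-hand side is the value at $z=0$ of $2\nabla(-\Delta)^{-1}e^{i\lambda\cdot z}$. Since $G=-\Delta H$, it follows that
$$I=\frac{2\kappa(a)^p}{\alpha!}\,\partial^\alpha\partial_iH(a/r)+o(1).$$
Inserting this in \eqref{pair}, we obtain $\partial^\alpha P_i(0)=\partial^\alpha\partial_iH(a/r)+o(1)$, which is (i).
\end{proof}

\appendix

\section{Uniform estimates near blowup points.}\label{sA}

We use three known results. The first two concern $\partial_tv=\Delta v+v^p$ with $p>1$ and $(N-2)p<N+2$. They remain true with a positive constant in front of $v^p$.
\begin{itemize}
\item[(a)] (Quittner \cite[Theorem 1]{Qui}.) There is no positive classical solution on $\R^N\times\R$.
\item[(b)] (Merle and Zaag \cite[Corollary 1.6]{MZ98}.) A solution on $\R^N\times(-\infty,0)$ with $0\le v\le C|t|^{-\beta}$ does not depend on $x$.
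\item[(c)] (Giga and Kohn \cite[Theorem 2.1]{GK}.) There is $\varepsilon_0=\varepsilon_0(M,N,p)>0$ with the following property. If $|\partial_tv-\Delta v|\le M(1+|v|^p)$ and $|v|\le\varepsilon_0|t|^{-\beta}$ in $B(a,\ell)\times(-\ell^2,0)$ for some $\ell\in(0,1]$, then $a$ is not a blowup point.
\end{itemize}

\begin{proof}[\textbf{Proof of Proposition \ref{unif}}]
(i) We follow the proof of \cite[Theorem 3.1]{PQS}. Let $d$ be the parabolic distance to the topological boundary of $B_{3R}\times(-9R^2,0)$. We claim that $u\le Cd^{-2\beta}$. If not, the doubling lemma of \cite{PQS} gives coefficients $V_k$, solutions $u_k$ and points $X_k$ such that, with $\ell_k=u_k(X_k)^{-1/(2\beta)}$,
$$d(X_k)>2k\ell_k,\qquad u_k\le2^{2\beta}u_k(X_k)\ \text{ within parabolic distance $k\ell_k$ of }X_k .$$
Then $\ell_k\to0$. We rescale around $X_k$ by $\ell_k$. Along a subsequence, the coefficients converge to a positive constant, by the $C^1$ bound. The solutions converge to a bounded nonnegative entire solution equal to $1$ at the origin. This limit is positive, by uniqueness for bounded solutions and the strong maximum principle. This contradicts (a). Hence $u\le C|t|^{-\beta}$ in $B_{5R/2}\times[-4R^2,0)$, and the rescaled Schauder estimates give (i).

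(ii) Consider a sequence of coefficients and solutions, with points $x_k\in B_{2R}$ and times $t_k\to0$. Rescale around $(x_k,0)$ by $\sqrt{|t_k|}$. A subsequence converges in $C^{2,1}_{loc}$ to a solution as in (b). Consequently,
\begin{equation}\label{flat}
|t|^{\beta+1/2}|\nabla u|+|t|^{\beta+1}|D^2u|\to0\quad\text{as }t\to0,
\end{equation}
uniformly with respect to $x\in B_{2R}$, $V$ and $u$. Thus $W_x(s)=e^{-\beta s}u(x,-e^{-s})$ satisfies
$$W_x'=-\beta W_x+V(x)W_x^p+o(1)\quad\text{as } s\to\infty,$$
with the same uniformity. Given a small $\vartheta\in(0,\varepsilon_0)$, there are therefore $s_\vartheta$ and $c_\vartheta>0$ such that, for $s\ge s_\vartheta$,
$$W_x'\ge c_\vartheta\ \text{ if }\ W_x\ge\kappa(x)+\vartheta,\qquad W_x'\le-c_\vartheta\ \text{ if }\ \vartheta\le W_x\le\kappa(x)-\vartheta .$$
Let $a\in\Sc$ and $s\ge s_\vartheta$. If $W_a(s)>\kappa(a)+\vartheta$, then $W_a$ is unbounded, which contradicts (i). If $W_a(s)<\kappa(a)-\vartheta$, then $W_x(s)<\kappa(x)-\vartheta$ for all $x$ near $a$. For these $x$, we get $W_x\le\vartheta$ after a time independent of $x$, which contradicts (c). Hence $|W_a(s)-\kappa(a)|\le\vartheta$. Together with \eqref{flat}, this proves (ii).

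(iii) Let $\ell^2=|x|^2+|t|$. If $d_0$ is small, (ii) gives $u(\cdot,-2\ell^2)\ge C^{-1}\ell^{-2\beta}$ on $B(a,\ell)$. Compare $u$ with the solution of the Dirichlet heat equation in $B(a,2\ell)$ which starts from this lower bound. We obtain $u\ge C^{-1}\ell^{-2\beta}$ on $\overline{B(a,\ell)}\times[-\ell^2,0)$, with a larger $C$.
\end{proof}

\section{The multiplicity bound.}\label{sB}

Ax's theorem \cite[Theorem 3]{Ax} states in particular the following. If $f_1,\dots,f_k\in t\C[[t]]$, $k\ge1$, are linearly independent over $\Q$, then
$$\trdeg_\C\C(f_1,\dots,f_k,e^{f_1},\dots,e^{f_k})\ge k+1 .$$

\begin{lemma}[\textbf{Transcendence of $\nabla H_\varphi$ along curves}]\label{ax}
For every $\varphi$ and every nonzero $z(t)\in(t\C[[t]])^N$, the field $\mathbb F_0=\C\big(z(t),\nabla H_\varphi(z(t))\big)$ has transcendence degree at least $N+1$ over $\C$.
\end{lemma}

\begin{proof}
Put
$$E_j=e^{i\lambda_j\cdot z(t)},\qquad C_j=\cos(\lambda_j\cdot z(t)+\varphi_j),\qquad \mathbb F=\C(z(t),E_1,\dots,E_J).$$
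Then $\mathbb F\supset\mathbb F_0$. Let $q^1,\dots,q^\ell\in\mathbb Z^J$ be a basis of the space of rational relations $\sum_jq_j\lambda_j\cdot z(t)=0$.

Take any $N$ linearly independent vectors $q\in\Q^J$. The determinant of the $N$ vectors $\sum_jq_j\lambda_j$ is a nonzero rational polynomial in the coordinates of the $\lambda_j$, so it does not vanish. Since $z(t)\ne0$, it follows that $\ell\le N-1$. It also follows that any $N$ of the $\lambda_j$ are linearly independent. By Ax's theorem,
\begin{equation}\label{td}
\trdeg_\C\mathbb F\ge J-\ell+1\ge4N+2 .
\end{equation}

The transcendence degree of $\mathbb F$ over $\mathbb F_0$ is the dimension of the space of derivations $D$ of $\mathbb F$ vanishing on $\mathbb F_0$. Such a derivation is determined by the elements $\delta_j=DE_j/E_j\in\mathbb F$. Applying $D$ to $\nabla H_\varphi(z(t))$ and to the identities $\prod_jE_j^{q^l_j}=1$, we find
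$$\sum_jC_j\delta_j\lambda_j=0,\qquad \sum_jq^l_j\delta_j=0\quad(1\le l\le\ell).$$
We claim that these $N+\ell$ linear equations are independent over $\mathbb F$. Otherwise there is $(\xi,\eta)\in\mathbb F^N\times\mathbb F^\ell$, not zero, such that
$$(\xi\cdot\lambda_j)C_j=\sum_l\eta_lq_j^l\qquad\text{for all }j .$$
The $q^l$ are independent, so $\xi\ne0$. Hence $\xi\cdot\lambda_j=0$ for at most $N-1$ indices. For every other index, $C_j\in\C(\xi,\eta)$, so that $E_j$ is algebraic over $\C(\xi,\eta)$. Counting $z(t)$, $(\xi,\eta)$ and the exceptional $E_j$, we get
$$\trdeg_\C\mathbb F\le N+(N+\ell)+(N-1)\le4N-2,$$
which contradicts \eqref{td}. This proves the claim. Thus $\trdeg_{\mathbb F_0}\mathbb F\le J-N-\ell$, and \eqref{td} gives the result.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{mult}}]
Suppose that the statement fails for some $d$. For each $n>d$ there are then $\varphi_n$ and $P_n$ satisfying \eqref{close} with $\varepsilon=1/n$, such that $\mm^n\not\subset(P_n)$. Set $I_{n,k}=(P_n)+\mm^{k+1}$. By Nakayama's lemma, $\mm^k\not\subset I_{n,k}$ for $0\le k\le n$. The ideals $I_{n,k}$ therefore decrease strictly with $k$ in this range, and
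$$\dim\mathcal R/I_{n,k}\ge k+1\qquad(k\le n).$$

By a diagonal extraction, we may assume that $\varphi_n\to\varphi$. We may also assume that, for each $k$, the space $I_{n,k}/\mm^{k+1}$ has eventually constant dimension and converges in the Grassmannian of $\mathcal R/\mm^{k+1}$. Call the limit $I_k/\mm^{k+1}$. The $I_k$ form a decreasing sequence of ideals with $\dim\mathcal R/I_k\ge k+1$. Hence $I=\bigcap_kI_k$ has infinite codimension.

Let $Y=\nabla H_\varphi\in\mathcal R^N$. Let $Y_n$ have the same Taylor coefficients as $Y$ up to degree $d$, and the same as $P_n$ in higher degrees. Then $Y_n\to Y$ coefficientwise. Modulo $I_{n,k}$, the components of $Y_n$ are polynomials in $z$ of degree at most $d$. So, for each $l\geq1$, the monomials of degree at most $l$ in $(z,Y_n)$ span in $\mathcal R/I_{n,k}$ a space of dimension at most $\binom{dl+N}N$.

Rank is lower semicontinuous, so the same bound holds for the monomials in $(z,Y)$ modulo $I_k$. For fixed $l$, the spaces of linear relations among these monomials modulo $I_k$ decrease with $k$, hence are eventually constant. The bound therefore holds modulo $I$.

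The complete Noetherian local ring $\mathcal R/I$ has infinite dimension over $\C$, so it has a quotient which is a domain of Krull dimension one. The normalization of this quotient is $\C[[t]]$. We obtain a nonzero formal curve $z(t)\in(t\C[[t]])^N$ on which all the elements of $I$ vanish. The monomials of degree at most $l$ in $(z(t),Y(z(t)))$ span a space of dimension $O(l^N)$. Thus no $N+1$ of these $2N$ series are algebraically independent, which contradicts Lemma \ref{ax}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{count}}]
Suppose that there are $P_n\in\mathcal P$ and points $z_n^0,\dots,z_n^K$ as in the statement, with $z_n^0\to0$. We may assume that $P_n\to P\in\mathcal P$. The origin is an isolated zero of $P$, of multiplicity $\mu=\dim\mathcal R/(P)\le K$; see \cite[\S5]{AGV}. Choose a ball $U\subset\C^N$ centered at $0$ and $\eta>0$ such that $0$ is the only zero of $P$ in $\overline U$ and $|P|\ge3\eta$ on $\partial U$. For $n$ large, $P_n$ is a branched covering of degree $\mu$ from $U\cap\{|P_n|<2\eta\}$ onto the ball of radius $2\eta$. Let $\zeta_1,\dots,\zeta_\mu$ be its zeros in $U$, counted with multiplicity.

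Let $z\in U$ with $|P_n(z)|<\eta$, and let $L$ be a complex linear form of norm one. The function
$$\xi\longmapsto\prod_{\zeta\in U,\ P_n(\zeta)=\xi}L(z-\zeta)$$
is holomorphic and uniformly bounded for $|\xi|<2\eta$, and it vanishes at $\xi=P_n(z)$. Its value at $0$ is therefore bounded by $C|P_n(z)|$. By homogeneity and compactness,
$$\sup_L\prod_i|L(z-\zeta_i)|\ge C^{-1}\prod_i|z-\zeta_i| .$$
It follows that $\min_i|z-\zeta_i|\le C|P_n(z)|^{1/\mu}$, with $C$ independent of $n$.

For $z=z_n^j$, the right-hand side is at most $C|z_n^j|^{(K+1)/\mu}$, which is less than $|z_n^j|/2$ for $n$ large. Since $|z_n^{j+1}|\le|z_n^j|/4$, the map $P_n$ has $K+1$ distinct zeros in $U$. This contradicts $\mu\le K$.
\end{proof}

\end{document}
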